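\documentclass[12pt,a4paper,reqno]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{teo}{Theorem}[section]
\newtheorem{prop}[teo]{Proposition}
\newtheorem{lemma}[teo]{Lemma}
\newtheorem{cor}[teo]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[teo]{Remark}
\numberwithin{equation}{section}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\ka}{\kappa}

\begin{document}

\title{The shape of a freezing infection in high dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Consider an infection in a Poisson population of independent random walks on $\ZZ^d$, in which infected particles stop moving. This is multi-particle diffusion limited aggregation. We find its macroscopic shape at every fixed density $\rho>0$, up to a factor that tends to one as $d\to\infty$. There is an explicit convex body $\cB$ such that, at large times $t$, the infected set lies in $(1+o(1))\rho t\cB$ and comes within distance $O(\log^2t)$ of every point of $(1-\epsilon_d)\rho t\cB$, where $\epsilon_d\to0$. The same proof identifies the high-dimensional limit shape of the Eden model in all directions at once. The model is not monotone, and our main tools replace subadditivity by a drift inequality for the front and a maximal inequality for the depletion of the population.
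\end{abstract}

\noindent 2020 Mathematics Subject Classification: 60K35, 82C22, 82C24.

\section{Introduction}

Two questions guide the study of infections in moving populations: does the infection advance with positive velocity, and does it have an asymptotic shape? Kesten and Sidoravicius~\cite{KS05,KS08} answered both for independent walks whose motion is unaffected by the infection. Baldasso and Teixeira~\cite{BT} obtained upper and lower velocities for the one-dimensional zero range process, and asked whether these agree. When the infection changes the jump rate of a particle, monotonicity is lost. Dauvergne and Sly~\cite{DS} nevertheless proved linear growth for any two positive rates.

We consider the extreme case in which infected particles do not move at all. Here the infection uses up the particles that it needs in order to advance, and even the first question becomes delicate.

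Put a Poisson number of particles, with mean $\rho$, independently at each site of $\ZZ^d\setminus\{0\}$. They are healthy, and they perform independent simple random walks with jump rate one. This is the zero range process with rate function $g(k)=k$. The infected set starts as $A_0=\{0\}$. When a healthy particle at $x$ tries to jump onto $A_t$, the jump is cancelled, $x$ is added to the infected set, and all particles at $x$ become infected and freeze. This process is known as multi-particle diffusion limited aggregation (MDLA).

For $d=1$ the growth is diffusive if $\rho<1$~\cite{KSdla}, linear if $\rho>1$~\cite{Sly}, and of order $t^{2/3}$ if $\rho=1$~\cite{ENS}. For $d\ge2$, Sly~\cite{Sly} proved that the diameter of $A_t$ grows linearly if $\rho>1$, and explained how to lower this threshold to $(3d-1)/(4d-2)$. He listed two open problems for $d\geq 2$: Eldan's conjecture that the growth is linear for all $\rho>0$, and a shape theorem. We solve both in an asymptotic sense, as the dimension grows.

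Let $e$ range over the $2d$ unit vectors of $\ZZ^d$, and define
\begin{equation}\label{eq:H}
H(\theta)=\frac1{2d}\sum_e e^{\theta\cdot e}=\frac1d\sum_{i=1}^d\cosh\theta_i,
\qquad
\cB=\{x\in\RR^d:\theta\cdot x\le H(\theta)\text{ for all }\theta\in\RR^d\}.
\end{equation}
Explicitly, $x\in\cB$ if and only if $\sum_i\big(dx_i\operatorname{arsinh}(dx_i)-\sqrt{1+(dx_i)^2}\big)\le0$.

The upper bound on the velocity is a first moment estimate.

\begin{teo}\label{teo:finite}
For all $d\ge1$ and $\rho>0$, almost surely, $A_t\subset\big(\rho t+(d+3)\log t\big)\cB$ for all large $t$.
\end{teo}

Our main result is that this bound is asymptotically sharp in every direction, however small the density.

\begin{teo}\label{teo:positive}
There are absolute constants $C$ and $d_0$ with the following property. Let $d\ge d_0$, $\rho\ge1/\log d$ and $\epsilon_d=C(\log d)^{-1/10}$. Then, almost surely, for all large $t$,
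\begin{equation}\label{eq:main}
\text{every point of }(1-\epsilon_d)\rho t\cB\text{ is within distance }C_d\log^2t\text{ of }A_t,
\end{equation}
where $C_d$ depends only on $d$.
\end{teo}

Thus, for fixed $\rho$ and large $d$, the infection advances with velocity $(1+o(1))\rho/\log d$ along an axis. Along a diagonal its Euclidean velocity is $(1+o(1))\alpha\rho/\sqrt d$, where $\alpha=\min_{s>0}s^{-1}\cosh s=1.508\ldots$. We also obtain the analogue, for frozen particles, of the main theorem of~\cite{DS}.

\begin{cor}\label{cor:healthy}
Under the hypotheses of Theorem~\ref{teo:positive}, almost surely, for all large $t$, there is no healthy particle in $(1-3\epsilon_d)\rho t\cB$ at time $t$.
\end{cor}

The Eden model is the growth process in which a site with $n$ infected neighbours becomes infected at rate $n/(2d)$. Equivalently, it is first-passage percolation with exponential weights of mean $2d$. It has a limit shape $\cB_{\rm Eden}$~\cite{Ri}.

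\begin{cor}\label{cor:eden}
For $d\ge d_0$, we have $(1-\epsilon_d)\cB\subset\cB_{\rm Eden}\subset\cB$.
\end{cor}

So in high dimensions MDLA is asymptotically as fast as an Eden model in which the supply of particles is never depleted.

\begin{remark}
These results have three limitations. They do not prove Eldan's conjecture in any fixed dimension, since $d$ must be large in terms of $\rho$. They confine the rescaled set between two nearby convex bodies, but do not show that it converges for fixed $d$. Finally, Lemma~\ref{lem:density} uses the independence of the walks, so other zero range processes are not covered. The exponent $1/10$ has not been optimised.
\end{remark}

\paragraph{Proof overview.}
Fix a target $o$, and rank the infected sites by their distance to $o$ in the norm whose unit ball is $\cB$. We summarise the leading sites in one number $Y$, a soft maximum that we call the front. It can only increase when a site is added. Hence lower bounds on the infection rates suffice, although the process is not monotone. There are two obstacles to such bounds.

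The first is \emph{screening}: a particle may be captured before it reaches a leading site. We weigh the leading sites by a function of their depth behind the front, whose logarithmic slope increases slowly with the depth. Every slope produces a drift of at least one, by the definition of $\cB$, so one weight serves all directions. The leading sites are so few that a walk in high dimensions almost never hits them. This gives a deterministic inequality, Proposition~\ref{prop:screening}, valid for every configuration far from the target.

The second is \emph{depletion}: a slow period empties the region ahead of the front, which slows the front further. We measure this by a length $\Lambda_t$, and show that the drift of the front is at least $K/\Lambda_t$ with $K$ large. After a time change, $\Lambda$ is bounded by a small multiple of its own Hardy--Littlewood maximal function, up to noise. The maximal inequality then shows that slow periods cost a negligible fraction of the time.

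\paragraph{Related works.}
MDLA goes back to Rosenstock and Marquardt~\cite{RM}. For particles obeying the exclusion rule, at density close to one, Sidoravicius and Stauffer~\cite{SS} proved that with positive probability the aggregate encloses a linearly growing ball. Procaccia, Wang and Zhang~\cite{PWZ} study a variant in which whole clusters attach. Infections with recovery on the zero range process are treated in~\cite{BHO}.

For the Eden model, the asymptotics along an axis are due to Dhar~\cite{Dh}; see also~\cite{AT}. The diagonal was bounded in~\cite{CEG} and determined by Martinsson~\cite{Ma}. Corollary~\ref{cor:eden} contains both asymptotics. We know of no earlier statement that is uniform in the direction.

Several ingredients are borrowed. The conditional density of Lemma~\ref{lem:density}, and its comparison with a receding barrier, are from~\cite{Sly}, where slow periods are handled by an induction on scales. Following only a fixed number of leading sites is suggested by branching random walks with selection~\cite{BD,BG}. The idea that many exposed tips accelerate an aggregate appears in~\cite{BY}.

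\paragraph{Structure of the paper.}
Section~\ref{sec:process} constructs the process and collects preliminary estimates. Theorem~\ref{teo:finite} is proved in Section~\ref{sec:finite}. Section~\ref{sec:front} defines the front and deals with screening. Section~\ref{sec:positive} deals with depletion, and proves Theorem~\ref{teo:positive} and the corollaries. The appendix proves three random walk estimates.

Throughout, $C$ denotes an absolute constant and $C_d$ a constant that depends only on $d$. Both may change from line to line.

\section{The infection process}\label{sec:process}

\subsection{The density of healthy particles}

Under $P_x$, let $W$ be a rate one simple random walk started at $x$, and let $(X_n)_{n\ge0}$ be its jump chain. Let $\Pi$ be a Poisson process of paths with intensity $\nu=\rho\sum_{y\ne0}P_y$. Its points are the paths that the particles would follow if they were never infected.

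A path $\gamma\in\Pi$ is healthy at time $t$ if $\gamma(s)\notin A_s$ for all $s\le t$. Given the process up to the time $T_n$ of the $n$th attachment, $T_{n+1}$ is the next time at which a healthy path jumps into $A_{T_n}$. The site $x_{n+1}$ from which it jumps is then added. This is well defined, because only finitely many paths visit a finite set in a finite time.

We work in the filtration $(\mathcal F_t)$ generated by $(A_t)$ alone. Let $n_t(x)$ be the number of neighbours of $x$ in $A_t$, and set
\begin{equation}\label{eq:density}
\rho_t(x)=\rho\,P_x\big[W_s\notin A_{t-s}\text{ for all }s\in[0,t]\big].
\end{equation}

\begin{lemma}\label{lem:density}
Almost surely $T_n\to\infty$. In the filtration $(\mathcal F_t)$, the site $x$ is added at rate $\rho_t(x)n_t(x)/(2d)$.
\end{lemma}

\begin{proof}
We use the Mecke equation~\cite[Theorem 4.1]{LP}: for $f\ge0$,
\[
\EE\sum_{\gamma\in\Pi}f(\gamma,\Pi)=\int\EE f(\gamma,\Pi\cup\{\gamma\})\,\nu(d\gamma).
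\]
Adding a path to $\Pi$ does not alter the infected set before that path first meets it. So, if $F(t,x)\ge0$ is predictable and vanishes for $t\ge\lim T_n$,
\[
\EE\sum_nF(T_n,x_n)=\EE\int\nu(d\gamma)\sum_tF(t,\gamma(t-))\,
\mathbf 1\{\gamma(s)\notin A_s\text{ for }s<t,\ \gamma(t)\in A_{t-}\},
\]
where on the right $A$ is built from $\Pi$ only. Compensating the jumps of $\gamma$ and reversing time, the right side becomes
\[
\EE\int_0^\infty\sum_xF(t,x)\,\rho_t(x)\frac{n_t(x)}{2d}\,dt .
\]
This identifies the rates. Their sum is at most $\rho|A_t|$, so $\EE|A_{t\wedge T_n}|\le e^{\rho t}$ by Gronwall's inequality, and $T_n\to\infty$.
\end{proof}

\subsection{The norm}

Let $N(x)=\sup_\theta\theta\cdot x/H(\theta)$. This is the norm with unit ball $\cB$.

\begin{lemma}\label{lem:norm}
The supremum is attained. The norm $N$ is smooth away from the origin, with second derivatives bounded by $C_d/N$. For $x\ne0$, the gradient $a=\nabla N(x)$ satisfies
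\begin{equation}\label{eq:a}
H(a)\le2\qquad\text{and}\qquad H(\lambda a)\ge\lambda\quad\text{for all }\lambda>0.
\end{equation}
\end{lemma}

\begin{proof}
The map $\nabla H$ is a diffeomorphism of $\RR^d$, so the Legendre transform $I$ of $H$ is smooth, and $\cB=\{I\le0\}$. Take $y\in\partial\cB$ and $\theta=\nabla I(y)$. Then $y=\nabla H(\theta)$ and $\theta\cdot y=H(\theta)\ge1$. Hence the supremum defining $N(y)$ is attained at $\theta$, and $\partial\cB$ is smooth and transversal to the rays from the origin. So $N$ is smooth away from the origin, and $a=\nabla N(y)=\theta/H(\theta)$. The bound on the second derivatives follows by homogeneity.

Since $s\sinh s\ge2(\cosh s-1)$, we have $H(\theta)=\theta\cdot\nabla H(\theta)\ge2(H(\theta)-1)$. Thus $H(a)\le H(\theta)\le2$. Finally, $H(\lambda a)\ge\lambda a\cdot y=\lambda$, because $y\in\cB$.
\end{proof}

Given a target $o\in\ZZ^d$, define the \emph{level} of a site by $\phi(z)=-N(z-o)$, and let $a(z)=\nabla\phi(z)$. As $H$ is even, $a(z)$ satisfies~\eqref{eq:a}. In particular,
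\begin{equation}\label{eq:count}
\#\{e:a(z)\cdot e>s\}\le4de^{-s}\qquad\text{and}\qquad|\phi(z+e)-\phi(z)|\le\log(4d).
\end{equation}
Far from the target the level is almost linear: if $N(z-o)\ge C_d$ and $|y-z|_1\le d$, then
\begin{equation}\label{eq:flat}
|\phi(y)-\phi(z)-a(z)\cdot(y-z)|\le d^{-3}\qquad\text{and}\qquad|a(y)-a(z)|_\infty\le d^{-3}.
\end{equation}

The following estimates are proved in Appendix~\ref{app}.

\begin{lemma}\label{lem:rw}
Let $d\ge5$. There are constants $C$ and $C_d$ such that the following hold.
\begin{enumerate}
\item[(a)] For every integer $k\ge1$, $\ \sum_{n\ge2k}\max_yP_0[X_n=y]\le C(2k/d)^k$.
\item[(b)] If $\beta<\phi(x)\le\beta'\le-C_d(1+\beta'-\beta)^2$, then
\[
P_x\big[\phi(W)\text{ enters }[\beta',\infty)\text{ before }(-\infty,\beta]\big]\ge\frac{\phi(x)-\beta-d^{-3}}{\beta'-\beta+\log(4d)}.
\]
\item[(c)] If $L\ge1$, $r\ge C_dL$, $N(x-o)\le r$ and $v\ge0$, then
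\[
P_x\big[N(W_s-o)\ge r+v+4s/L\text{ for some }s\ge0\big]\le e^{-v/(2L)}.
\]
\end{enumerate}
\end{lemma}

\section{Finite velocity}\label{sec:finite}

\begin{proof}[Proof of Theorem~\ref{teo:finite}]
Since $\rho_t(x)\le\rho$, Lemma~\ref{lem:density} shows that $Z_t=\sum_{z\in A_t}e^{\theta\cdot z}$ has drift at most $\rho H(\theta)Z_t$. Hence $\PP[z\in A_t]\le\exp(\rho tH(\theta)-\theta\cdot z)$. Choose $\theta$ with $\theta\cdot z=H(\theta)N(z)$. As $H\ge1$, we get $\PP[z\in A_t]\le e^{\rho t-N(z)}$ whenever $N(z)\ge\rho t$. Summing over $z$,
\[
\PP\big[A_t\not\subset(\rho t+L)\cB\big]\le C_d(1+\rho t+L)^de^{-L}.
\]
Take $t=n/\rho$ and $L=(d+2)\log n$, and use the Borel--Cantelli lemma and the monotonicity of $A_t$ in $t$.
\end{proof}

\section{The front}\label{sec:front}

From now on $d$ is larger than an absolute constant, and
\[
\ka=(\log d)^{1/10}.
\]
One step changes the level by at most $\log(4d)\le2\ka^{10}$. This section is deterministic: we fix the target $o$ and a finite nonempty set $A\subset\ZZ^d$.

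\subsection{Definition of the front}

For $u\in\RR$, define the slope and the weight by
\[
\lambda(u)=\min\big\{\ka,\ \ka^{-1}e^{u/\ka^{11}}\big\},\qquad w(u)=\exp\Big(-\int_0^u\lambda(v)\,dv\Big).
\]
The slope equals $\ka$ from $u_*=2\ka^{11}\log\ka$ onwards. We will use repeatedly that
\begin{equation}\label{eq:slow}
|\log\lambda(u)-\log\lambda(u')|\le\ka^{-11}|u-u'|,\qquad\text{and}\qquad w(u)\le e^{-u/\ka}\ \text{ for }u\ge0.
\end{equation}
Set $\ell=\ka^{13}$ and $Q=\lceil1/w(\ell)\rceil$, so that $Q\le2e^{\ka^{14}}=2d^{\ka^4}$.

Let $S$ consist of the $Q$ sites of $A$ with the highest levels, with ties broken arbitrarily. If $|A|<Q$, let $S=A$. The \emph{front} $Y=Y(A)$ is the unique solution of
\begin{equation}\label{eq:Y}
\sum_{z\in S}w\big(Y-\phi(z)\big)=1 .
\end{equation}
It does not decrease when a site is added, nor when the level of a site is raised. Call $u_x=Y-\phi(x)$ the \emph{depth} of a site $x$, and $w(u_x)$ its weight. Since $w(0)=1$ and $Qw(\ell+1)<1$,
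\begin{equation}\label{eq:Ymax}
\max_A\phi\le Y\le\max_A\phi+\ell+1 .
\end{equation}
Let $w_*$ be the smallest weight in $S$ if $|A|\ge Q$, and let $w_*=0$ otherwise. Then $w_*\le1/Q\le w(\ell)$. In particular,
\begin{equation}\label{eq:inS}
\text{every site of $A$ of depth less than $\ell$ belongs to $S$.}
\end{equation}
Finally, let $\bar\lambda=\sum_{z\in S}\lambda(u_z)w(u_z)$ be the mean slope. It lies in $[1/\ka,\ka]$.

\begin{lemma}\label{lem:gain}
If $x\notin A$ and $0<c\le\min\{2/\ka,\ w(u_x)-w_*\}$, then
\[
\min\{Y(A\cup\{x\})-Y(A),2\}\ge(1-C/\ka)\,c/\bar\lambda .
\]
\end{lemma}

\begin{proof}
By lowering the level of $x$, we may assume that $w(u_x)=c+w_*\le3/\ka$. Then $\lambda(u_x)w(u_x)\le9/\ka^2\le9\bar\lambda/\ka$. Indeed, $\lambda(u_x)\le3/\ka$ if $u_x\le\ka^{11}$, and $w(u_x)\le1/d$ otherwise.

For $0\le\Delta\le2$, \eqref{eq:slow} gives $w(u)-w(u+\Delta)\le(1+1/\ka)\lambda(u)w(u)\Delta$. Add $x$ to $S$ and, if $|A|\ge Q$, remove the lowest site of $S$. The sum of $w(u_z+\Delta)$ over the resulting set is at least
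\[
1+c-(1+1/\ka)(1+9/\ka)\bar\lambda\Delta .
\]
This is at least one for $\Delta=(1-C/\ka)c/\bar\lambda$, and this value of $\Delta$ is at most $2$.
\end{proof}

\subsection{Screening}

Let $n(x)$ be the number of neighbours of $x$ in $A$, and let
\[
h(x)=P_x\big[\phi(W)\text{ enters }[Y+\ka^{12},\infty)\text{ before }W\text{ visits }A\big].
\]
Note that $h=0$ on $A$.

\begin{prop}\label{prop:screening}
If $Y(A)\le-C_d$, then
\[
\sum_{x\notin A}\frac{n(x)}{2d}\,h(x)\min\{Y(A\cup\{x\})-Y(A),2\}\ge1-C/\ka .
\]
\end{prop}

\begin{proof}
Call $z\in S$ \emph{shallow} if $u_z\le u_*$, and \emph{deep} if $u_*<u_z\le\ell+1$. The other sites of $S$ contribute at most $\ka Qw(\ell+1)\le2\ka e^{-\ka}\le\ka^{-2}$ to $\bar\lambda$.

We will select some pairs $(z,e)$, with $z$ shallow or deep, and give each a number $c(z,e)\ge0$. Whenever this number is positive, it will satisfy the hypothesis on $c$ in Lemma~\ref{lem:gain}, with $x=z+e$. By that lemma, and since $\bar\lambda\ge1/\ka$, it suffices to prove that
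\begin{equation}\label{eq:goal}
\frac1{2d}\sum_{(z,e)\text{ selected}}c(z,e)\,h(z+e)\ge(1-C/\ka)\sum_{z\text{ shallow or deep}}\lambda(u_z)w(u_z)-C\ka^{-2}.
\end{equation}
When a pair is fixed, we write $x=z+e$, $u=u_z$ and $a=a(z)$. The hypothesis on $Y(A)$ allows us to use~\eqref{eq:flat} and Lemma~\ref{lem:rw}(b) throughout.

\medskip
\noindent\emph{Step 1: visits to $S$.}
Let $k=\lceil3\ka^4\rceil$ and $n_0=2k\le7\ka^4$. By Lemma~\ref{lem:rw}(a), for every starting point,
\begin{equation}\label{eq:late}
P_x[X_n\in S\text{ for some }n\ge n_0]\le CQ(2k/d)^k\le1/d .
\end{equation}
Earlier visits are controlled only on average. For $R>0$, let
\[
b_R(z,e)=P_{z+e}\big[X_n\in S\text{ and }c(z,e)\le R\,w(u_{X_n})\text{ for some }n\le n_0\big].
\]
Then $c(z,e)b_R(z,e)\le R\sum_{n\le n_0}\sum_{y\in S}w(u_y)P_{z+e}[X_n=y]$. Recall that $\sum_xP_x[X_n=y]=1$. So, for any family of pairs in which each site occurs at most $m$ times as $z+e$, \eqref{eq:Y} gives
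\begin{equation}\label{eq:early}
\sum_{(z,e)}c(z,e)\,b_R(z,e)\le Rm(n_0+1).
\end{equation}

\medskip
\noindent\emph{Step 2: selecting the shallow pairs.}
A finite set $V\subset\ZZ^d$ spans at most $|V|\log_2|V|$ edges. To see this, cut $V$ into two nonempty parts by a hyperplane orthogonal to an axis. The cut edges form a matching, so they are no more numerous than the smaller part, and the claim follows by induction.

Let $V$ consist of $S$ and its neighbours. Every nonempty subset of $V$ then contains a vertex with at most $2\log_2|V|\le4\ka^{14}$ neighbours in that subset. Removing such vertices one at a time, we obtain an ordering of $V$ in which each vertex has at most $4\ka^{14}$ later neighbours.

Let $z$ be shallow. Call $(z,e)$ \emph{heavy} if $a\cdot e>\ka^9/4$, and \emph{light} otherwise. Select all heavy pairs, and those light pairs in which $z$ comes later than $z+e$. Each $z$ then has at most $4\ka^{14}$ unselected pairs, all of them light. By~\eqref{eq:count} and~\eqref{eq:flat}, each site occurs as $z+e$ in at most
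\begin{equation}\label{eq:mult}
4\ka^{14}+4de^{1-\ka^9/4}\le2de^{-\ka^9/5}
\end{equation}
selected shallow pairs.

For shallow $z$, put $c(z,e)=\min\{2/\ka,(w(u_x)-w_*)_+\}$. Note that $w_*\le w(\ell)\le d^{-2}w(u)$. We claim that
\begin{equation}\label{eq:shallowsum}
\frac1{2d}\sum_{e:\,(z,e)\text{ selected}}c(z,e)\ge(1-C/\ka)\lambda(u)w(u).
\end{equation}

Suppose first that $u\le3\ka^{10}$, so that $\lambda(u)\le(1+C/\ka)/\ka$. At least $d$ directions have $a\cdot e\ge0$. For these, $w(u_x)-w_*\ge w(u)/2$, and hence $c(z,e)\ge2w(u)/\ka$. All but $4\ka^{14}$ of them are selected, which gives~\eqref{eq:shallowsum}.

Suppose now that $u>3\ka^{10}$. Then $w(u_x)\le e^{-\ka^9}$, so the truncation at $2/\ka$ has no effect. Within one step of $u$, the slope lies between $\lambda_-=(1-3/\ka)\lambda(u)$ and $\lambda_+=(1+3/\ka)\lambda(u)$. By~\eqref{eq:flat},
\[
\frac{w(u_x)}{w(u)}\ge(1-d^{-2})\min\{e^{\lambda_-a\cdot e},e^{\lambda_+a\cdot e}\}\ge(1-d^{-2})\,e^{\lambda_-a\cdot e}-C/\ka ,
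\]
where we used that $e^{-s}-e^{-(1+\eta)s}\le\eta$ for $s,\eta\ge0$. A light pair has $c(z,e)\le2d^{1/4}w(u)$, so the unselected pairs contribute at most $w(u)/\ka$ to the average over $e$. Since $H\ge1$, the left side of~\eqref{eq:shallowsum} is therefore at least $(1-C/\ka)H(\lambda_-a)w(u)$. The claim now follows from the inequality $H(\lambda_-a)\ge\lambda_-$ in~\eqref{eq:a}.

\medskip
\noindent\emph{Step 3: escape for the shallow pairs.}
Here $u_x\le\ka^{12}$. Consider the following two events for the walk started at $x$.

The first is that its level enters $[Y+\ka^{12},\infty)$ before $(-\infty,Y-\ell]$. This has probability at least $1-C/\ka$, by Lemma~\ref{lem:rw}(b). Until that entrance, the only sites of $A$ that the walk can visit are those of $S$, by~\eqref{eq:inS}.

The second is that each of its first $n_0$ steps $e'$ satisfies $a(x)\cdot e'\ge-\ka$. This has probability at least $1-2n_0e^{-\ka}\ge1-1/\ka$, by~\eqref{eq:count}. On this event, for $n\le n_0$,
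\[
w(u_{X_n})\ge e^{-\ka(n_0\ka+d^{-3})}w(u_x)\ge e^{-8\ka^6}c(z,e).
\]

Together with~\eqref{eq:late}, this gives $h(x)\ge1-C/\ka-b_R(z,e)$ with $R=e^{8\ka^6}$. By~\eqref{eq:early} and~\eqref{eq:mult},
\[
\frac1{2d}\sum_{\text{selected shallow}}c(z,e)\,b_R(z,e)\le(n_0+1)e^{8\ka^6-\ka^9/5}\le\ka^{-2}.
\]
In view of~\eqref{eq:shallowsum}, the shallow sites supply their part of~\eqref{eq:goal}.

\medskip
\noindent\emph{Step 4: the deep pairs.}
Let $z$ be deep, so that $\lambda(u)=\ka$. Select $(z,e)$ if $a\cdot e\ge1/10$, and put
\[
c(z,e)=w(u)\,e^{\ka\,a\cdot e/4}.
\]
We have $H(2a)\ge2$ by~\eqref{eq:a}, and the unselected directions contribute at most $e^{1/5}<5/4$ to $H(2a)$. Therefore
\begin{equation}\label{eq:deepsum}
\frac1{2d}\sum_{e:\,(z,e)\text{ selected}}c(z,e)\ge\tfrac34\,e^{(\ka/4-2)/10}\,w(u)\ge e^{\ka/50}w(u).
\end{equation}

Fix a selected pair, and let $\beta=\phi(z)+a\cdot e/2$. The slope is at least $0.9\ka$ within one step of $u$. So every site $y$ with $\phi(y)>\beta$ satisfies
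\begin{equation}\label{eq:above}
w(u_y)\ge e^{0.45\ka\,a\cdot e}w(u)\ge e^{\ka/50}c(z,e).
\end{equation}
This applies to $y=x$. Since $w_*\le w(u)\le c(z,e)$ and $w(u_x)\le e^{-\ka^9}$, the number $c(z,e)$ satisfies the hypothesis of Lemma~\ref{lem:gain}.

By Lemma~\ref{lem:rw}(b), the level of the walk from $x$ enters $[Y+\ka^{12},\infty)$ before $(-\infty,\beta]$ with probability at least $1/(50\ell)$. Any site of $A$ visited until then is higher than $z$, so it belongs to $S$, and it satisfies~\eqref{eq:above}. With~\eqref{eq:late}, we get $h(x)\ge1/(60\ell)-b_R(z,e)$ for $R=e^{-\ka/50}$. By~\eqref{eq:early} with $m=2d$,
\[
\frac1{2d}\sum_{\text{selected deep}}c(z,e)\,b_R(z,e)\le(n_0+1)e^{-\ka/50}\le\ka^{-2}.
\]
Finally, $e^{\ka/50}/(60\ell)\ge\ka=\lambda(u)$. By~\eqref{eq:deepsum}, the deep sites also supply their part of~\eqref{eq:goal}.
\end{proof}

\section{Positive velocity}\label{sec:positive}

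\subsection{The depletion length}

Let $L_0=\ka^{11}$. For a nondecreasing c\`adl\`ag function $(Y_t)_{t\ge0}$, define the \emph{depletion length}
\begin{equation}\label{eq:Lambda}
\Lambda_t=\min\Big\{L\ge L_0:\ Y_t-Y_r\ge\frac{4(t-r)}{L}-L\ \text{ for all }r\in[0,t]\Big\}.
\end{equation}
It is right-continuous in $t$, and $\Lambda_t\le L_0+2\sqrt t$.

Fix a target $o$ and take $Y_t=Y(A_t)$, so that $Y_0=-N(o)$. The next lemma bounds the drift of this process, with jumps truncated at $2$.

\begin{lemma}\label{lem:drift}
There are constants $C$ and $C_d$ such that, with $K=(1-C/\ka)\rho L_0$, whenever $Y_t\le-C_d\Lambda_t^2$,
\[
\sum_{x\notin A_t}\rho_t(x)\frac{n_t(x)}{2d}\min\{Y(A_t\cup\{x\})-Y_t,2\}\ge\frac K{\Lambda_t}.
\]
\end{lemma}

\begin{proof}
Write $L=\Lambda_t$ and $J=\ka L\ge\ka^{12}$. We bound the probability in~\eqref{eq:density} by letting the walk pass through three stages. Recall that $A_{t-s}\subset A_t$.

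First, the walk reaches a level at least $Y_t+\ka^{12}$ without visiting $A_t$. This has probability $h(x)$, computed for $A=A_t$.

Second, it reaches a level at least $Y_t+J$ before any level at most $Y_t$. By~\eqref{eq:Ymax}, it avoids $A_t$ meanwhile. By Lemma~\ref{lem:rw}(b), this has probability at least
\[
\frac{\ka^{12}-d^{-3}}{J+\log(4d)}\ge(1-C/\ka)\frac{L_0}{L}.
\]

Now $N(W-o)\le r$, where $r=-Y_t-J\ge C_dL$. By~\eqref{eq:Ymax} and~\eqref{eq:Lambda}, every $y\in A_{t-s}$ satisfies
\[
N(y-o)\ge-Y_{t-s}\ge r+(J-L)+4s/L .
\]
So, third, the walk avoids $A_{t-s}$ at all later times $s\le t$ with probability at least $1-e^{-(\ka-1)/2}$, by Lemma~\ref{lem:rw}(c).

The strong Markov property gives $\rho_t(x)\ge(1-C/\ka)\rho\,h(x)L_0/L$, and Proposition~\ref{prop:screening} completes the proof.
\end{proof}

\subsection{Recovery from slow periods}

We now show that a drift of at least $K/\Lambda_t$ produces a velocity close to $K/L_0$. Given $Y$ and $K$, define the clock
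\[
\Gamma(t)=\int_0^t\frac K{\Lambda_r}\,dr .
\]
It is continuous, strictly increasing and unbounded. Let $\tau$ be its inverse. When $Y$ is adapted, each $\tau(s)$ is a bounded stopping time.

\begin{prop}\label{prop:recovery}
Let $K\ge32$. Let $Y$ be an adapted nondecreasing c\`adl\`ag process such that
\begin{equation}\label{eq:superm}
\exp\Big(-\frac1\ka\Big[Y_t-Y_0-\Big(1-\frac1\ka\Big)\Gamma(t)\Big]\Big)\quad\text{is a supermartingale.}
\end{equation}
Then, for each integer $n\ge2$, with probability at least $1-C_dn^{-d-2}$,
\[
\tau(n)\le\Big(1+\frac C\ka\Big)\frac{nL_0}K,\qquad
Y_{\tau(n)}-Y_0\ge\Big(1-\frac2\ka\Big)n,\qquad
\sup_{t\le\tau(n)}\Lambda_t\le C_d\log n .
\]
\end{prop}

\begin{proof}
Write $y(s)=Y_{\tau(s)}$ and $\tilde\Lambda(s)=\Lambda_{\tau(s)}$, so that $\tau(s)-\tau(s')=K^{-1}\int_{s'}^s\tilde\Lambda$. Define the noise and the one-sided maximal operator by
\[
R(s)=\sup_{0\le s'\le s}\Big\{\Big(1-\frac2\ka\Big)(s-s')-\big(y(s)-y(s')\big)\Big\},
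\qquad
Mf(s)=\sup_{0\le s'<s}\frac1{s-s'}\int_{s'}^sf .
\]

\medskip
\noindent\emph{Step 1: a deterministic bound.}
We claim that, for $s>0$,
\begin{equation}\label{eq:key}
\tilde\Lambda(s)\le\max\big\{L_0,\ R(s),\ \tfrac14M\tilde\Lambda(s)\big\}.
\end{equation}
Indeed, let $L$ be the right side. Since $K\ge32$, for every $s'<s$,
\[
\frac{4(\tau(s)-\tau(s'))}L\le\frac{4(s-s')M\tilde\Lambda(s)}{KL}\le\frac{s-s'}2\le y(s)-y(s')+L .
\]
So $L$ satisfies the condition in~\eqref{eq:Lambda} at time $\tau(s)$.

As $\tilde\Lambda$ is bounded on $[0,n]$, \eqref{eq:key} gives
\begin{equation}\label{eq:sup}
\sup_{[0,n]}\tilde\Lambda\le\max\Big\{L_0,\ \sup_{[0,n]}R\Big\}.
\end{equation}
It also shows that $f=\tilde\Lambda-L_0\ge0$ satisfies $f\le R+\frac14Mf$. The one-sided Hardy--Littlewood inequality~\cite{HL} states that $\|Mf\|_2\le2\|f\|_2$ in $L^2[0,n]$. Hence $\|f\|_2\le2\|R\|_2$, and by the Cauchy--Schwarz inequality,
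\begin{equation}\label{eq:tau}
K\tau(n)=nL_0+\int_0^nf\le nL_0+2\sqrt n\,\|R\|_2 .
\end{equation}

\medskip
\noindent\emph{Step 2: the noise.}
For integers $0\le m\le i$, let
\[
E_{i,m}=\{y(i)-y(i-m)\le(1-2/\ka)m\}.
\]
By~\eqref{eq:superm}, optional stopping and Markov's inequality,
\begin{equation}\label{eq:q}
\PP[E_{i,m}\mid\mathcal F_{\tau(i-m)}]\le q_m:=e^{-m/\ka^2}.
\end{equation}
The case $i=m=n$ gives the second assertion.

Let $V_i$ be the largest $m\le i$ for which $E_{i,m}$ occurs. Since $y$ is nondecreasing, $R(s)\le V_{\lfloor s\rfloor}+2$. By~\eqref{eq:q} and a union bound, $\max_{i\le n}V_i\le C_d\log n$ with probability at least $1-C_dn^{-d-2}$. With~\eqref{eq:sup}, this gives the third assertion.

Let $Z_m$ be the number of $i\in[m,n]$ for which $E_{i,m}$ occurs, and let $p=\lfloor n^{1/5}\rfloor$. Within one residue class of $i$ modulo $m$ there are at most $n/m$ such events, and~\eqref{eq:q} applies to them successively. The exponential of their count thus has mean at most $e^{2q_mn/m}$. Hence
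\[
\PP[Z_m>2nq_m+mp]\le me^{-p}.
\]
Moreover, $Z_m=0$ for all $m>p$, except with probability $n\sum_{m>p}q_m$. So, with probability at least $1-C_dn^{-d-2}$,
\[
\sum_{i\le n}V_i^2\le\sum_{m\le p}m^2(2nq_m+mp)\le C\ka^6n .
\]
On this event $\|R\|_2\le C\ka^3\sqrt n$. Since $L_0=\ka^{11}$, the first assertion follows from~\eqref{eq:tau}.
\end{proof}

\subsection{Proof of Theorem~\ref{teo:positive}}

\begin{proof}
Take $K$ from Lemma~\ref{lem:drift}. The hypothesis $\rho\ge\ka^{-10}$ gives $K\ge(1-C/\ka)\ka\ge32$.

Fix an integer $n\ge2$ and a target $o$ with $N(o)\le(1-2/\ka)n$. With the constant $C_d$ of Lemma~\ref{lem:drift}, let
\[
\sigma=\inf\{t\ge0:Y_t>-C_d\Lambda_t^2\}.
\]
After time $\sigma$, redefine $Y$ as $Y_\sigma+(t-\sigma)K/L_0$, and compute $\Lambda$ and $\Gamma$ from this modified process. Nothing changes up to and including time $\sigma$.

The modified process satisfies~\eqref{eq:superm}. Before $\sigma$, this follows from Lemmas~\ref{lem:density} and~\ref{lem:drift} and the inequality
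\[
1-e^{-\Delta/\ka}\ge\frac1\ka\Big(1-\frac1\ka\Big)\min\{\Delta,2\},\qquad\Delta\ge0 .
\]
After $\sigma$ it holds because $\Lambda\ge L_0$.

On the event of Proposition~\ref{prop:recovery} we have $Y_{\tau(n)}\ge0$. Since $Y$ is negative before $\sigma$, this forces
\[
\sigma\le\tau(n)\le t_n:=(1+C/\ka)\,n/\rho .
\]
By right-continuity, $-Y_\sigma\le C_d\Lambda_\sigma^2\le C_d\log^2n$. By~\eqref{eq:Ymax}, the set $A_{t_n}$ then contains a site within distance $C_d\log^2n$ of $o$.

There are at most $C_dn^d$ targets for each $n$. By the Borel--Cantelli lemma, almost surely, for all large $n$, every lattice point of $(1-2/\ka)n\cB$ is within distance $C_d\log^2n$ of $A_{t_n}$. Taking the largest $n$ with $t_n\le t$ proves~\eqref{eq:main}.
\end{proof}

\subsection{Proof of the corollaries}

\begin{proof}[Proof of Corollary~\ref{cor:healthy}]
For an integer $n$, let $n'=(1-\epsilon_d)n$, and let $G_n$ be the event that~\eqref{eq:main} holds at time $n'$. Set
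\[
B_n=(1-\epsilon_d)^2\rho n\cB,\qquad B_n'=(1-3\epsilon_d)\rho(n+1)\cB .
\]
Let $U_n$ be the number of particles that are healthy at time $n$ and whose paths visit $B_n'$ during $[n,n+1]$. A path that is healthy at time $n$ has not affected $A_{n'}$. So the Mecke equation gives
\[
\EE[U_n\mathbf 1_{G_n}]\le\EE\Big[\mathbf 1_{G_n}\,\nu\big(\gamma\text{ avoids }A_{n'}\text{ during }[n',n]\text{ and visits }B_n'\text{ during }[n,n+1]\big)\Big].
\]
Below, $c>0$ may depend on $d$ and $\rho$.

The distance from $B_n'$ to the complement of $B_n$ is of order $n$. By standard large deviation bounds, the paths that are outside $B_n$ at some time in $[n',n]$ therefore contribute at most $e^{-cn}$, for large $n$.

On $G_n$, a walk in $B_n$ is within distance $C_d\log^2n$ of $A_{n'}$. By the local central limit theorem, it lies in $A_{n'}$ after a time $\log^4n$ with probability at least $c(\log n)^{-2d}$. So the paths that stay in $B_n$ contribute at most $\rho|B_n\cap\ZZ^d|\exp(-cn/(\log n)^{2d+4})$.

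Both bounds are summable in $n$, and $G_n$ occurs for all large $n$. Hence, almost surely, $U_n=0$ for all large $n$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:eden}]
The proofs of Theorems~\ref{teo:finite} and~\ref{teo:positive} use only that the rate at which a site $x\notin A_t$ is added lies between $\rho_t(x)n_t(x)/(2d)$ and $\rho\,n_t(x)/(2d)$, where $\rho_t$ is the function~\eqref{eq:density} of the history of the process. The Eden model has this property with $\rho=1$, so both theorems apply to it. Divide by $t$ and let $t\to\infty$.
\end{proof}

\appendix

\section{Proof of Lemma~\ref{lem:rw}}\label{app}

(a) Let $\psi=d^{-1}\sum_i\cos\xi_i$, with $\xi$ uniform on $[-\pi,\pi]^d$. By Fourier inversion and the Cauchy--Schwarz inequality, the sum is at most
\[
E\Big[\frac{|\psi|^{2k}}{1-|\psi|}\Big]\le E[\psi^{4k}]^{1/2}\,E\big[(1-|\psi|)^{-2}\big]^{1/2}.
\]
By Jensen's inequality, the last expectation is at most its value for $d=5$, which is finite. The steps of a closed walk can be matched into opposite pairs, so
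\[
E[\psi^{4k}]=P_0[X_{4k}=0]\le(4k-1)!!\,(2d)^{-2k}\le(2k/d)^{2k}.
\]

(b) Let $\mathcal L$ be the generator of $W$, and let $T$ be the exit time of $\phi(W)$ from $(\beta,\beta')$. In this strip, Lemma~\ref{lem:norm} gives $|\mathcal L\phi|\le C_d/|\beta'|$. Also, $|\nabla\phi|\ge1/C_d$. If the constant in the hypothesis is large enough, it follows that $\mathcal L(\phi-\beta)^2\ge1/C_d$ in the strip. Optional stopping then gives $E_xT\le C_d(1+\beta'-\beta)^2$. Enlarging the constant in the hypothesis again, we obtain
\[
E_x[\phi(W_T)-\beta]\ge\phi(x)-\beta-C_dE_xT/|\beta'|\ge\phi(x)-\beta-d^{-3}.
\]
The variable $\phi(W_T)-\beta$ is nonpositive if the exit is at the bottom. By~\eqref{eq:count}, it is at most $\beta'-\beta+\log(4d)$ if the exit is at the top. The claim follows.

(c) Let $G(x)=\sqrt{r^2+N(x-o)^2}$ and $f=e^{G/L}$. The gradient of $G$ equals $\nabla N$ times a number in $[0,1]$, and it is Lipschitz with constant $C_d/r$. For $\vartheta\in[0,1]$ and $a$ as in~\eqref{eq:a}, the power series of $\cosh$ gives $H(\vartheta a)\le1+\vartheta^2$. Hence, if $r/L$ is larger than a constant depending on $d$,
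\[
\frac{\mathcal Lf}f\le e^{C_d/(rL)}(1+L^{-2})-1\le\frac2{L^2}.
\]
So $f(W_s)e^{-2s/L^2}$ is a supermartingale. Where $N\ge r$, the derivative of $G$ with respect to $N$ is at least $1/2$. On the event in the statement, the supermartingale thus reaches $e^{v/(2L)}$ times its initial value. Doob's inequality concludes the proof.\qed

\end{document}
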